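\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mn}{\mathbb N}
\newcommand{\bu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\sym}{\operatorname{sym}}

\begin{document}

\title[Sign changes of Kloosterman sums]{Sign changes of Kloosterman sums to moduli with three prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that, for fixed nonzero integers $m$ and $n$, the Kloosterman sums $S(m,n;c)$ take both signs infinitely often, with values of size $\sqrt c$, as $c$ runs over the products of three distinct primes.
\end{abstract}

\maketitle

\noindent {\bf Mathematics Subject Classification (2010)}: 11L05, 11N36, 11P32 \newline

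\noindent {\bf Keywords}: almost primes, Kloosterman sums, linear equations in primes, sign changes

\section{Introduction}

Kloosterman sums occur throughout analytic number theory, and their dependence on the modulus has long been a subject of study. For integers $m$, $n$ and $c\geq 1$, they are defined by
\begin{align*}
S(m,n;c)=\sum_{\substack{x \bmod c\\ (x,c)=1}} e\Big(\frac{mx+n\overline x}{c}\Big),
\end{align*}
where $e(z)=e^{2\pi i z}$ and $x\overline x\equiv 1 \pmod c$. \newline

These sums are real, and Weil's bound asserts that $|S(m,n;p)|\leq 2\sqrt p$ for primes $p\nmid mn$. N. M. Katz \cite{Katz80} conjectured that the numbers $S(1,1;p)/\sqrt p$ follow the Sato--Tate law as $p$ varies. This would imply that $S(1,1;p)$ changes sign infinitely often, but even that much is open. One therefore asks for sign changes along square-free moduli $c$ for which $\omega(c)$, the number of prime factors of $c$, is as small as possible. \newline

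The first such result is due to \'E. Fouvry and Ph. Michel \cite{FM}. Combining sieve methods, spectral theory and $\ell$-adic cohomology, they showed that $S(1,1;c)$ takes each sign for $\gg X/\log X$ square-free $c\leq X$ with $\omega(c)\leq 23$. The number $23$ was lowered to $18$ by J. Sivak-Fischler \cite{SF}, to $15$ by K. Matom\"aki \cite{Mat}, and to $10$ and then $7$ by P. Xi \cite{Xi1,Xi2}. The smallest unconditional value of which we are aware is $6$, obtained by T. Zhang and M. Zhong \cite{ZZ}. Assuming the existence of suitable exceptional characters, S. Drappeau and J. Maynard \cite{DM} reached $2$. \newline

In this paper we reduce the number of prime factors to three. We allow arbitrary fixed $m$ and $n$, as well as a twist by any multiplicative choice of signs.

\begin{theorem}
\label{thm1}
Let $m,n$ be nonzero integers and let $\ell\equiv 11 \pmod{12}$ be a prime not dividing $mn$. Let $\mathcal C$ be the set of square-free integers of the form $pq$ or $\ell pq$, with $p$ and $q$ prime. There is a constant $\delta>0$ such that, for any multiplicative function $g:\mn\to\{\pm1\}$, either sign $\epsilon=\pm1$ and all large $X$,
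\begin{align*}
\#\big\{c\leq X:\ c\in\mathcal C,\ \ \epsilon g(c)S(m,n;c)\geq \delta\sqrt c\big\}\gg \frac{X}{(\log X)^4}.
\end{align*}
\end{theorem}

At the cost of one more logarithm, the number of prime factors can be prescribed exactly.

\begin{theorem}
\label{thm2}
Let $m,n$ be nonzero integers and let $k\geq3$. There is a constant $\delta>0$ such that, for any multiplicative function $g:\mn\to\{\pm1\}$, either sign $\epsilon=\pm1$ and all large $X$,
\begin{align*}
\#\big\{c\leq X:\ \mu^2(c)=1,\ \ \omega(c)=k,\ \ \epsilon g(c)S(m,n;c)\geq \delta\sqrt c\big\}\gg \frac{X}{(\log X)^5}.
\end{align*}
\end{theorem}

Katz also asked whether the normalized Kloosterman sums could be, up to sign, the Hecke eigenvalues of a Maass form. As part of a stronger result, P. Xi \cite{Xi3} showed that the two sequences differ at infinitely many square-free moduli with at most $100$ prime factors. Given a real multiplicative function $\lambda$, we can choose $g$ so that $g(c)\lambda(c)\geq0$ for all square-free $c$. Theorem \ref{thm2} then gives the following.

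\begin{corollary}
There is an absolute constant $\delta>0$ such that, for any real multiplicative function $\lambda$ and any real number $\alpha$, infinitely many products $c$ of three distinct primes satisfy
\begin{align*}
\Big|\frac{S(1,1;c)}{\sqrt c}-\alpha\lambda(c)\Big|\geq\delta.
\end{align*}
\end{corollary}

The method of \cite{FM} and its successors rests on cancellation in sums of Kloosterman sums over the modulus. We use no such cancellation. Instead, we arrange a few moduli in a cycle so that each factor of a Kloosterman sum at a large prime occurs exactly twice. For example, if $p_1$, $p_2$, $p_3=p_1+2p_2$ and $p_4=6p_1+11p_2$ are distinct primes other than $11$, then the sign of
\begin{align*}
S(1,1;11p_1p_2)\,S(1,1;11p_2p_3)\,S(1,1;11p_3p_4)\,S(1,1;p_4p_1)
\end{align*}
depends only on $p_1$ and $p_2$ modulo $11$. For some residue classes it is negative, and both signs then occur among the four factors. The required patterns of primes are supplied by the work of B. Green, T. Tao and T. Ziegler \cite{GT1,GT2,GTZ}. To ensure that the sums have size $\sqrt c$, we appeal to the vertical Sato--Tate law, an idea that goes back to Ph. Michel \cite{Michel}. \newline

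We stress that the problem remains open for moduli with one or two prime factors, and that our lower bounds are smaller than $X/\log X$ by a power of $\log X$. Our argument cannot be applied to products of two odd primes alone. Indeed, the largest prime $P$ in a cycle would need two distinct odd neighbours $q,q'<P$ with $q\equiv\pm q' \pmod P$, which is impossible by parity.

\section{Preliminaries}

We collect here the facts on Kloosterman sums and on primes that are used later. The letter $p$, with or without subscript, always denotes a prime. We fix $m$ and $n$, and for $(w,d)=1$ we put
\begin{align*}
K_d(w)=S(m\overline w,n\overline w;d).
\end{align*}
This depends only on $w$ modulo $d$. The substitution $x\mapsto -x$ shows that $K_d(w)$ is real and that
\begin{align}
\label{even}
K_d(-w)=K_d(w).
\end{align}
By the Chinese remainder theorem, we have for pairwise coprime $d$, $d'$, $w$ that
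\begin{align}
\label{twisted}
K_{dd'}(w)=K_d(d'w)K_{d'}(dw).
\end{align}

\begin{lemma}
\label{lemsigns}
If $d$ is square-free and $(w,d)=1$, then $K_d(w)\neq0$. If $\ell\geq11$ is a prime not dividing $mn$, then $K_\ell$ takes both positive and negative values.
\end{lemma}
\begin{proof}
By \eqref{twisted}, it suffices to prove the first assertion for $d=p$. In that case $K_p(w)$ is a sum of $p-1$ roots of unity of order dividing $p$. It is thus congruent to $-1$ modulo the prime ideal $(1-e(1/p))$ of $\mz[e(1/p)]$, and so is nonzero. \newline

For the second assertion, let $F(t)=S(mt,nt;\ell)$, so that $F(0)=\ell-1$ and $F(t)=K_\ell(\overline t)$ for $\ell\nmid t$. The congruence $mx+n\overline x\equiv0 \pmod \ell$ has at most two solutions. The congruence $mx+n\overline x\equiv my+n\overline y \pmod \ell$ holds when $x\equiv y$ or $mxy\equiv n$, and so has at least $2\ell-4$ solutions. Orthogonality now gives
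\begin{align*}
\Big|\sum_{t=1}^{\ell-1}F(t)\Big|\leq \ell+1,\qquad
\sum_{t=1}^{\ell-1}F(t)^2\geq \ell(2\ell-4)-(\ell-1)^2>(\ell+1)(\ell-3).
\end{align*}
If $F(1),\dots,F(\ell-1)$ all had the same sign, then by Weil's bound the second sum would be at most $2\sqrt\ell(\ell+1)$. This is impossible, as $\ell-3>2\sqrt\ell$.
\end{proof}

The next lemma is a special case of the main theorem of \cite{GT1} on linear equations in primes. The two conjectures assumed there were proved in \cite{GT2} and \cite{GTZ}, so the result is unconditional.

\begin{lemma}
\label{lemGTZ}
Let $L_1,\dots,L_r$ be fixed, pairwise non-proportional linear forms in two variables with non-negative integer coefficients. Fix $W\geq1$ and $\bb\in\mz^2$. Suppose that for every prime $p$ there is a vector $\bu\equiv\bb\pmod W$ with $p\nmid L_1(\bu)\cdots L_r(\bu)$. Then, for large $N$, there are $\gg N^2(\log N)^{-r}$ integer vectors $\bu\in[N,2N]^2$ with $\bu\equiv\bb\pmod W$ for which $L_1(\bu),\dots,L_r(\bu)$ are all prime.
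\end{lemma}

For $p\nmid a$ we write $S(a,1;p)=2\sqrt p\cos\theta_p(a)$ with $\theta_p(a)\in[0,\pi]$, and we set $\sym_j\theta=\sin((j+1)\theta)/\sin\theta$. We need the vertical Sato--Tate law in the following standard form (compare \cite{Michel}).

\begin{lemma}
\label{lemKatz}
Let $j\geq1$, $B\geq1$ and $p\nmid ad$. For any integer $b$ and any interval $I$ of length at most $Bp$, we have
\begin{align*}
\sum_{\substack{y\in I,\ p\nmid y\\ y\equiv b \bmod d}}\sym_j\theta_p(a\overline y^{\,2})\ll_{j,B}\sqrt p\log p.
\end{align*}
\end{lemma}
\begin{proof}
We may take $p$ odd. The Kloosterman sheaf of rank $2$ has geometric monodromy group $\mathrm{SL}_2$, by \cite[Theorem 11.1]{Katz88}. As this group is connected, it is also the geometric monodromy group of the pullback under $y\mapsto ay^{-2}$. The $j$-th symmetric power of the pullback is therefore geometrically irreducible of rank $j+1\geq2$, and its conductor is bounded in terms of $j$. The same is true after tensoring with an Artin--Schreier sheaf attached to a linear function. Deligne's theorem \cite{Deligne} then yields, for every integer $h$,
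\begin{align*}
\sum_{y=1}^{p-1}\sym_j\theta_p(a\overline y^{\,2})\,e\Big(\frac{hy}{p}\Big)\ll_j\sqrt p.
\end{align*}
The lemma follows on writing $y=b+dy'$ and completing the sum over $y'$.
\end{proof}

Finally, we record a consequence of Selberg's upper bound sieve (see \cite[Chapter 6]{IK}).

\begin{lemma}
\label{lemsieve}
Fix an integer $\kappa\geq1$ and a number $z_0\geq2\kappa$. For each prime $\varpi$ with $z_0<\varpi\leq z$, let $\Omega_\varpi$ be a set of $\kappa$ residue classes modulo $\varpi$. Let $(a_y)_{y\in\mz}$ be a finitely supported sequence of non-negative numbers such that
\begin{align*}
\Big|\sum_{y\equiv b\bmod d}a_y-\frac Yd\Big|\leq R
\end{align*}
for all $d\leq z^2$ and all $b$, where $Y,R\geq0$. Then the sum of $a_y$ over those $y$ which lie in none of the $\Omega_\varpi$ is
\begin{align*}
\ll_{\kappa,z_0}\frac{Y}{(\log z)^\kappa}+Rz^3.
\end{align*}
\end{lemma}

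\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Cycles of moduli}

We prove the two theorems together. For Theorem \ref{thm1}, we set $r=4$ and $M=1$. For Theorem \ref{thm2}, we set $r=5$, fix a prime $\ell\equiv11\pmod{12}$ not dividing $mn$, and fix a product $M$ of $k-3$ distinct primes not dividing $6\ell$. From now on all constants may depend on $m$, $n$, $\ell$ and $M$, but not on $g$. \newline

Write $\ell=12s-1$. For $\bu=(u,v)$ we define
\begin{align}
\label{forms}
L_1=u,\quad L_2=u+2v,\quad L_3=3u+4v,\quad L_4=(18s-1)u+2\ell v,\quad L_5=9su+\ell v.
\end{align}
These forms are pairwise non-proportional. Each has coprime coefficients, since $(18s-1,2\ell)=(9s,\ell)=1$. A direct computation gives
\begin{align}
\label{relations}
\begin{split}
&L_4-\ell L_2=6sL_1,\qquad L_3-L_1=2L_2,\qquad L_2+L_4=6sL_3,\\
&L_1+\ell L_3=2L_4,\qquad\ \, L_1+L_4=2L_5.
\end{split}
\end{align}

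We use only the forms $L_1,\dots,L_r$, and read all indices modulo $r$. Put
\begin{align*}
(d_1,\dots,d_r)=
\begin{cases}
(\ell,\ell,\ell,1), & r=4,\\
(\ell M,\ell M,\ell M,2M,2M), & r=5.
\end{cases}
\end{align*}
We claim that for each $i$, with a suitable choice of sign,
\begin{align}
\label{cycle}
d_{i-1}L_{i-1}\equiv\pm d_iL_{i+1}\pmod{L_i}.
\end{align}
For $i=2,3$ this is given by the second and third relations in \eqref{relations}. When $r=4$, the cases $i=1,4$ are the first and fourth relations. When $r=5$, the remaining cases follow from
\begin{align*}
2L_5\equiv L_4\equiv\ell L_2 \ \ (\mathrm{mod}\ L_1),\qquad
\ell L_3\equiv-L_1\equiv-2L_5 \ \ (\mathrm{mod}\ L_4),\qquad
L_4\equiv-L_1 \ \ (\mathrm{mod}\ L_5).
\end{align*}

For large $N$, let $\mathcal U(N)$ be the set of integer vectors $\bu\in[N,2N]^2$ for which the numbers $p_i=L_i(\bu)$, $1\leq i\leq r$, are all prime. These primes are distinct, because $L_1<L_2<L_3<L_5<L_4$ for positive $u$ and $v$. To each $\bu\in\mathcal U(N)$ we attach the square-free moduli
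\begin{align*}
c_i=d_ip_ip_{i+1},\qquad 1\leq i\leq r.
\end{align*}
They lie in $\mathcal C$ when $r=4$, and they have exactly $k$ prime factors when $r=5$. We further set
\begin{align*}
A_i(\bu)=K_{d_i}(p_ip_{i+1}),\qquad B_i(\bu)=K_{p_i}(d_ip_{i+1}).
\end{align*}
By \eqref{even} and \eqref{cycle}, we also have $B_i(\bu)=K_{p_i}(d_{i-1}p_{i-1})$. It then follows from \eqref{twisted} that
\begin{align}
\label{factor}
S(m,n;c_i)=K_{d_i}(p_ip_{i+1})K_{p_i}(d_ip_{i+1})K_{p_{i+1}}(d_ip_i)=A_i(\bu)B_i(\bu)B_{i+1}(\bu).
\end{align}
Since $g(c_i)=g(d_i)g(p_i)g(p_{i+1})$, multiplying around the cycle gives our main identity,
\begin{align}
\label{identity}
\prod_{i=1}^r g(c_i)S(m,n;c_i)=\Big(\prod_{i=1}^r g(d_i)\Big)\Big(\prod_{i=1}^rA_i(\bu)\Big)\Big(\prod_{i=1}^rB_i(\bu)\Big)^2.
\end{align}

The theorems now reduce to the two propositions below. The first controls the sign of \eqref{identity}, and the second the size of its factors.

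\begin{proposition}
\label{propsign}
For either sign $\sigma=\pm1$ and all large $N$, we have
\begin{align*}
\#\Big\{\bu\in\mathcal U(N):\ \sigma\prod_{i=1}^rA_i(\bu)>0\Big\}\gg\frac{N^2}{(\log N)^r}.
\end{align*}
\end{proposition}

\begin{proposition}
\label{propsize}
Let $0<\eta<1$ and $1\leq i\leq r$. For $N$ large in terms of $\eta$, we have
\begin{align*}
\#\big\{\bu\in\mathcal U(N):\ |B_i(\bu)|\leq\eta\sqrt{p_i}\big\}\ll\frac{\eta N^2}{(\log N)^r},
\end{align*}
where the implied constant does not depend on $\eta$.
\end{proposition}

\subsection{Deduction of the theorems}

Take $N$ to be a small constant multiple of $\sqrt X$, so that $c_i\leq X$ for all $\bu\in\mathcal U(N)$ and all $i$. Choose
\begin{align*}
\sigma=-(-\epsilon)^r\prod_{i=1}^rg(d_i).
\end{align*}
By Propositions \ref{propsign} and \ref{propsize}, there is a fixed $\eta>0$ for which $\gg X(\log X)^{-r}$ vectors $\bu\in\mathcal U(N)$ satisfy
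\begin{align*}
\sigma\prod_{i=1}^rA_i(\bu)>0\qquad\text{and}\qquad |B_i(\bu)|>\eta\sqrt{p_i}\quad(1\leq i\leq r).
\end{align*}

For such a vector, the product \eqref{identity} has sign $-(-\epsilon)^r$. Its $r$ factors therefore cannot all have sign $-\epsilon$, and so $\epsilon g(c_i)S(m,n;c_i)>0$ for some $i$. Let $\delta_0$ be the least of the finitely many numbers $|K_{d_j}(w)|/\sqrt{d_j}$ with $1\leq j\leq r$ and $(w,d_j)=1$. Then $\delta_0>0$ by Lemma \ref{lemsigns}, and \eqref{factor} shows that for this $i$,
\begin{align*}
\epsilon g(c_i)S(m,n;c_i)\geq\delta_0\eta^2\sqrt{c_i}.
\end{align*}

The modulus $c_i$ determines the set $\{p_i,p_{i+1}\}$ of its two largest prime factors, and the values of two non-proportional forms determine $\bu$. Hence each modulus arises from at most $2r$ vectors. This gives Theorems \ref{thm1} and \ref{thm2} with $\delta=\delta_0\eta^2$. It remains to prove the two propositions.

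\section{Proof of Proposition \ref{propsign}}

We shall apply Lemma \ref{lemGTZ} with $W=2\ell M$. We first check that for every prime $p$ there is a vector at which none of the forms \eqref{forms} vanishes modulo $p$. For $p=2$ we take $(u,v)=(1,s+1)$. For $p=3$ we take $(u,v)=(1,2)$, where the five forms are congruent to $1,2,2,1,1$, since $\ell\equiv2\pmod3$. For $p\geq5$, each form vanishes at exactly one of the $p+1\geq6$ points of the projective line modulo $p$, so at least one point is left. \newline

We may thus fix the class of $\bb$ modulo $2M$ so that every $L_i(\bb)$ is coprime to $2M$. Modulo $\ell$ we take $\bb\equiv(4t,-t)$, where $t\not\equiv0\pmod\ell$ is still to be chosen. As $12s\equiv1\pmod\ell$, we have
\begin{align*}
\big(L_1(\bb),\dots,L_5(\bb)\big)\equiv(4t,2t,8t,2t,3t)\pmod\ell.
\end{align*}
These classes are nonzero, so the hypothesis of Lemma \ref{lemGTZ} holds for every such $t$. \newline

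Let $\bu\in\mathcal U(N)$ with $\bu\equiv\bb\pmod W$. By \eqref{twisted},
\begin{align*}
A_i(\bu)=\prod_{p\mid d_i}K_p\Big(\frac{d_i}{p}\,p_ip_{i+1}\Big).
\end{align*}
Denote by $A'$ the product, over all $i$, of the factors with $p\neq\ell$. It depends only on the class of $\bb$ modulo $2M$, and it is nonzero by Lemma \ref{lemsigns}. The prime $\ell$ divides $d_i$ exactly when $i=1,2,3$, and for these $i$ we have $d_i/\ell=M$. Moreover,
\begin{align*}
p_1p_2\equiv8t^2,\qquad p_2p_3\equiv p_3p_4\equiv16t^2\pmod\ell.
\end{align*}
It follows that
\begin{align}
\label{Aprod}
\prod_{i=1}^rA_i(\bu)=A'\,K_\ell(16Mt^2)^2\,K_\ell(8Mt^2).
\end{align}

Since $\ell\equiv3\pmod4$, every nonzero class modulo $\ell$ has the form $\pm8Mt^2$. By \eqref{even} and Lemma \ref{lemsigns}, we can therefore choose $t$ so that \eqref{Aprod} has sign $\sigma$. Lemma \ref{lemGTZ} provides $\gg N^2(\log N)^{-r}$ vectors of $\mathcal U(N)$ in the resulting class modulo $W$, and Proposition \ref{propsign} follows.

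\section{Proof of Proposition \ref{propsize}}

As $L_i$ has coprime coefficients, there is an integral linear form $L^*$ such that $\bu\mapsto(L_i(\bu),L^*(\bu))$ is a bijection of $\mz^2$. For $j\neq i$ we write
\begin{align*}
L_j=\alpha_jL_i+\beta_jL^*,\qquad \alpha_j,\beta_j\in\mz.
\end{align*}
The forms being pairwise non-proportional, the integers $\beta_j$ and $\alpha_j\beta_{j'}-\alpha_{j'}\beta_j$ $(j\neq j')$ are nonzero. We fix $z_0\geq2r$ exceeding all of them in absolute value. \newline

For $\bu\in\mathcal U(N)$, put $p=L_i(\bu)$ and $y=L^*(\bu)$. There is a constant $C$ such that $N\leq p\leq CN$ and $|y|\leq CN$. We have $p_{i+1}\equiv\beta_{i+1}y\pmod p$, and in particular $p\nmid y$. For large $N$ we also have $p\nmid mnd_i\beta_{i+1}$, and hence
\begin{align*}
B_i(\bu)=K_p(d_i\beta_{i+1}y)=2\sqrt p\cos\theta_p(a\overline y^{\,2}),\qquad\text{where}\quad a\equiv mn\,\overline{d_i\beta_{i+1}}^{\,2}\pmod p.
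\end{align*}

We now fix $p$. Let $T(p)$ be the number of $y$ with $|y|\leq CN$ and $p\nmid y$ such that $|2\cos\theta_p(a\overline y^{\,2})|\leq\eta$ and such that the $r-1$ numbers $\alpha_jp+\beta_jy$ are primes not less than $N$. There are $\ll N/\log N$ choices for $p$, so it suffices to show that
\begin{align}
\label{Tp}
T(p)\ll\frac{\eta N}{(\log N)^{r-1}}.
\end{align}

The set of $\theta\in[0,\pi]$ with $|2\cos\theta|\leq\eta$ has mass at most $2\eta/\pi$ for the Sato--Tate measure $\frac2\pi\sin^2\theta\,d\theta$. The functions $\sym_j\theta$ are orthonormal for this measure and span the polynomials in $\cos\theta$. By the Weierstrass approximation theorem, there is thus a finite sum
\begin{align*}
\Psi(\theta)=\sum_{j=0}^J\psi_j\sym_j\theta,\qquad 0<\psi_0\leq\eta,
\end{align*}
depending only on $\eta$, such that $\Psi\geq0$ on $[0,\pi]$ and $\Psi(\theta)\geq1$ whenever $|2\cos\theta|\leq\eta$. \newline

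Set $a_y=\Psi(\theta_p(a\overline y^{\,2}))$ if $|y|\leq CN$ and $p\nmid y$, and $a_y=0$ otherwise. Let $z=N^{1/10}$. Every $d\leq z^2$ is coprime to $p$, so Lemma \ref{lemKatz} gives, for all such $d$ and all $b$,
\begin{align*}
\sum_{y\equiv b\bmod d}a_y=\frac{2C\psi_0N}{d}+O_\eta\big(\sqrt N\log N\big).
\end{align*}

For a prime $\varpi$ with $z_0<\varpi\leq z$, let $\Omega_\varpi$ consist of the classes $-\alpha_j\overline{\beta_j}p$ modulo $\varpi$, for $j\neq i$. These $r-1$ classes are distinct, by the choice of $z_0$ and because $\varpi<p$. Each $y$ counted by $T(p)$ avoids every $\Omega_\varpi$ and has $a_y\geq1$. Lemma \ref{lemsieve} with $\kappa=r-1$ now yields
\begin{align*}
T(p)\ll\frac{\eta N}{(\log N)^{r-1}}+O_\eta\big(N^{4/5}\log N\big).
\end{align*}
This gives \eqref{Tp} once $N$ is large in terms of $\eta$, and Proposition \ref{propsize} is proved.

\begin{thebibliography}{99}

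\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{DM} S. Drappeau and J. Maynard, \emph{Sign changes of Kloosterman sums and exceptional characters}, Proc. Amer. Math. Soc. \textbf{147} (2019), 61--75.

\bibitem{FM} \'E. Fouvry and Ph. Michel, \emph{Sur le changement de signe des sommes de Kloosterman}, Ann. of Math. (2) \textbf{165} (2007), 675--715.

\bibitem{GT1} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. (2) \textbf{171} (2010), 1753--1850.

\bibitem{GT2} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. (2) \textbf{175} (2012), 541--566.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. (2) \textbf{176} (2012), 1231--1372.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ., vol. 53, American Mathematical Society, Providence, 2004.

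\bibitem{Katz80} N. M. Katz, \emph{Sommes exponentielles}, Ast\'erisque \textbf{79} (1980).

\bibitem{Katz88} N. M. Katz, \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups}, Ann. of Math. Stud., vol. 116, Princeton University Press, Princeton, 1988.

\bibitem{Mat} K. Matom\"aki, \emph{A note on signs of Kloosterman sums}, Bull. Soc. Math. France \textbf{139} (2011), 287--295.

\bibitem{Michel} Ph. Michel, \emph{Autour de la conjecture de Sato--Tate pour les sommes de Kloosterman. I}, Invent. Math. \textbf{121} (1995), 61--78.

\bibitem{SF} J. Sivak-Fischler, \emph{Crible asymptotique et sommes de Kloosterman}, Bull. Soc. Math. France \textbf{137} (2009), 1--62.

\bibitem{Xi1} P. Xi, \emph{Sign changes of Kloosterman sums with almost prime moduli}, Monatsh. Math. \textbf{177} (2015), 141--163.

\bibitem{Xi2} P. Xi, \emph{Sign changes of Kloosterman sums with almost prime moduli. II}, Int. Math. Res. Not. IMRN (2018), no. 4, 1200--1227.

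\bibitem{Xi3} P. Xi, \emph{When Kloosterman sums meet Hecke eigenvalues}, Invent. Math. \textbf{220} (2020), 61--127.

\bibitem{ZZ} T. Zhang and M. Zhong, \emph{Sign changes of Kloosterman sums with moduli having at most six prime factors}, preprint, 2024.

\end{thebibliography}

\end{document}
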